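\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\Rot}{{\mathcal R}}
\newcommand{\Wc}{{W(C_0,\ell^1)}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\title{Gabor bases with continuous windows in the Wiener algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the lattices in $\R^2$ for which the amalgam Balian--Low theorem is true. A lattice of covolume one carries
a Gabor frame with a window in $\Wc$ if and only if it has no nonzero point on the frequency axis. In that case it
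carries an orthonormal basis with a continuous window of faster than exponential decay, and a Riesz basis with a
continuous window of arbitrarily small support. We also prove a sharp pointwise Balian--Low theorem: for $\alpha,\beta>1$,
the bounds $g(x)=O(\abs{x}^{-\alpha})$ and $\hat g(\xi)=O(\abs{\xi}^{-\beta})$ are possible for the window of a lattice
Gabor basis of $L^2(\R)$ exactly when $(\alpha-1)(\beta-1)\le 1/4$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent For a window $g\in L^2(\R^d)$ and a lattice $\Lambda\subseteq\R^{2d}$, consider the Gabor system
$\G(g,\Lambda)=\{\pi(\lambda)g:\lambda\in\Lambda\}$, where
\begin{align*}
\pi(t,\omega)g(x)=e^{2\pi i\omega\cdot x}g(x-t).
\end{align*}
It is a \emph{frame} with bounds $A,A'>0$ if $\sum_\lambda\abs{\ip{f}{\pi(\lambda)g}}^2$ lies between $A\norm{f}_2^2$ and
$A'\norm{f}_2^2$ for all $f$. Frames can exist only when $\Lambda$ has covolume at most one, and at covolume one they are
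Riesz bases (see \cite{Gr01,GK}). Theorems of Balian--Low type say that the window of such a basis cannot be both smooth
and well localized. One of the basic results of this kind concerns the space $\Wc$ of continuous functions with
\begin{align*}
\norm{g}_W:=\sum_{j\in\Z^d}\ \sup_{x\in[0,1]^d}\abs{g(x+j)}<\infty .
\end{align*}
The \emph{amalgam Balian--Low theorem} of Benedetto, Heil and Walnut \cite{BHW} states that if
$\G(g,a\Z\times a^{-1}\Z)$ is a frame, then neither $g$ nor $\hat g$ belongs to $\Wc$. In particular, $g$ cannot be
continuous and compactly supported.

The extensions of this theorem to general lattices replace $\Wc$ by the smaller Feichtinger algebra $M^1$, which is
invariant under all metaplectic operators. Windows in $M^1$ were excluded for symplectic lattices in \cite{GHHK}, for all
lattices through the stability theorem of \cite{FK}, and for irregular sets in \cite{AFK,GOR}. These works leave open
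whether the theorem itself, with its original hypothesis, holds for every lattice. Even in dimension one the question
includes a square lattice turned through a generic angle.

Here we answer this question completely in dimension one. Call a point $(0,\omega)$ with $\omega\neq0$ a \emph{pure
modulation}. We prove that a lattice $\Lambda\subseteq\R^2$ of covolume one excludes windows in $\Wc$ if and only if it
contains a pure modulation (Theorem \ref{th_main}). On every other lattice there is an orthonormal basis whose window is
continuous and decays faster than any exponential, and there is a Riesz basis whose window is continuous and supported in
a prescribed interval. For example,
\begin{align*}
\{e^{2\pi inx}g(x-m-n\theta):m,n\in\Z\}
\end{align*}
is an orthonormal basis for some $g\in\Wc$ exactly when $\theta$ is irrational. No Diophantine condition is needed. The
positive half of the result holds in all dimensions: a single pure modulation in a symplectic lattice excludes windows in
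$\Wc$ (Theorem \ref{th_obstruction}).

We then find the restriction on pointwise decay that does hold on all lattices in $\R^2$. Suppose that
\begin{align}
\label{eq_decay}
\abs{g(x)}\le C(1+\abs{x})^{-\alpha},\qquad \abs{\hat g(\xi)}\le C(1+\abs{\xi})^{-\beta},\qquad \alpha,\beta>1.
\end{align}
By \cite{BHW}, no such window generates a basis on a rectangular lattice. We show that on an arbitrary lattice one must
have $(\alpha-1)(\beta-1)\le1/4$, and that all these pairs occur for orthonormal bases (Theorem \ref{th_pointwise}). Thus
the best simultaneous decay of $g$ and $\hat g$ is $\abs{x}^{-3/2}$. Similarly, the best H\"older exponent of a compactly
supported window is $1/2$.

Our main tool is a class of windows whose Zak transform is an analytic function with values in the Banach algebra of
functions of bounded variation. Jumps allow such a Zak transform to avoid the value zero. By Oskolkov's theorem on the
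Talbot effect \cite{Os}, the jumps are invisible in the window when $\theta$ is irrational. Since the algebra is
inverse-closed in $L^\infty$, continuity and exponential decay also pass to the dual window. This use of an
inverse-closed algebra follows \cite{GL} and, for continuous windows in the Wiener algebra, \cite{BCKOR}.

Section \ref{sec_zak} collects the properties of the Zak transform that we need. Section \ref{sec_bv} contains the
construction of windows. In Section \ref{sec_blt} we characterize the lattices for which the amalgam theorem holds, and
in Section \ref{sec_sharp} we obtain the sharp exponents.

\section{Symplectic lattices and the Zak transform}\label{sec_zak}

We write $T_t=\pi(t,0)$, $M_\omega=\pi(0,\omega)$, $e_n(y)=e^{2\pi in\cdot y}$, $\T^d=\R^d/\Z^d$ and
$\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx$. The bracket $\ip{\cdot}{\cdot}$ denotes the inner product of $L^2$ and its
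extension to pairs formed by a function in the Schwartz class $\Sch$ and a tempered distribution. The symbol $\lesssim$
indicates an inequality up to a constant.

\subsection{A normal form}
A lattice is \emph{symplectic} if it equals $S\Z^{2d}$ for a symplectic matrix $S$. For $d=1$ these are all the lattices of
covolume one. To a real symmetric $d\times d$ matrix $B$ we associate the symplectic lattice
\begin{align*}
\Lambda_B=\{(m+Bk,k):m,k\in\Z^d\}.
\end{align*}
Given an invertible matrix $a$ and a symmetric matrix $c$, put
\begin{align}
\label{eq_V}
S_0=\begin{pmatrix}a&0\\ ca&a^{-T}\end{pmatrix},\qquad
Vf(x)=\abs{\det a}^{-1/2}e^{\pi ix\cdot cx}f(a^{-1}x).
\end{align}
The operator $V$ is unitary, and $V\pi(z)V^{-1}$ is a unimodular multiple of $\pi(S_0z)$. Hence $\G(g,\Lambda_B)$ and
$\G(Vg,S_0\Lambda_B)$ have the same frame bounds. Moreover, $V$ maps each of $\Wc$ and $\Sch$ onto itself, and $S_0$ maps
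the set of pure modulations onto itself.

\begin{lemma}\label{lem_normal}
Every symplectic lattice has the form $\Lambda=S_0\Lambda_B$. If $d=1$ and $\Lambda$ contains no pure modulation, then
one can take $a>0$ arbitrarily small and $B=\theta\in(0,1)$ irrational.
\end{lemma}

\begin{proof}
Let $\Lambda=S\Z^{2d}$. Like every Lagrangian subspace, $S^{-1}(\{0\}\times\R^d)$ is transversal to one of the $2^d$
coordinate Lagrangian subspaces. The latter is the image of $\R^d\times\{0\}$ under an integer symplectic matrix $J$.
Then $\Lambda=SJ\Z^{2d}$, and the upper left block $a$ of $SJ$ is invertible. Block elimination gives
$SJ=S_0\left(\begin{smallmatrix}I&B\\0&I\end{smallmatrix}\right)$, where $B$ and $c$ are symmetric because $SJ$ is symplectic.

If $d=1$ and there is no pure modulation, the first coordinates of the points of $\Lambda$ form a dense subgroup of $\R$.
So $\Lambda$ has a primitive vector with an arbitrarily small first coordinate $a>0$. We use it as the first column of $S$
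and take $J=I$. The resulting $\theta$ is irrational, since otherwise $\Lambda_\theta$ would contain a pure modulation.
Finally, $\Lambda_{\theta+1}=\Lambda_\theta$.
\end{proof}

\subsection{The Zak transform of a symplectic lattice}
Let $U_B$ be the unitary operator on $L^2(\T^d)$ with $U_Be_n=e^{\pi in\cdot Bn}e_n$. For $f\in L^2(\R^d)$ and almost every
$\omega\in\R^d$, define the following elements of $L^2(\T^d)$:
\begin{align}
\label{eq_zak}
P_\omega f=\sum_{n\in\Z^d}\hat f(n+\omega)e_n,\qquad Z_Bf(\cdot,\omega)=U_BP_\omega f .
\end{align}
By Plancherel's theorem, $Z_B$ is unitary from $L^2(\R^d)$ onto $L^2(\T^d\times[0,1)^d)$. A shift of the summation index
gives, for $m,k\in\Z^d$,
\begin{align}
\label{eq_quasi}
Z_Bf(y,\omega+k)&=e^{\pi ik\cdot Bk}e^{-2\pi ik\cdot y}Z_Bf(y-Bk,\omega),\\
\label{eq_diag}
Z_B\bigl(\pi(m+Bk,k)f\bigr)(y,\omega)&=e^{\pi ik\cdot Bk}e^{2\pi i(k\cdot(y-B\omega)-m\cdot\omega)}Z_Bf(y,\omega).
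\end{align}
For $f\in\Sch$ we have $Z_Bf(z)=\ip{f}{\pi(z)\Theta_B}$, where $\Theta_B=\sum_ne^{-\pi in\cdot Bn}e_n$. Accordingly, for
$\Lambda=S_0\Lambda_B$ we set
\begin{align*}
\Theta=V\Theta_B,\qquad Zf(z)=\ip{f}{\pi(z)\Theta},\qquad z\in\R^{2d}.
\end{align*}
Then $Zf(z)$ equals $Z_B(V^{-1}f)(S_0^{-1}z)$ up to a smooth unimodular factor that does not depend on $f$. This extends
$Z$ to $L^2(\R^d)$. The next proposition transfers the standard properties of the Zak transform \cite[Chapter 8]{Gr01} to
this setting.

\begin{prop}\label{prop_zak}
Let $\Lambda$ be a symplectic lattice and $f,g\in L^2(\R^d)$.
\begin{itemize}
\item[(a)] For $\lambda\in\Lambda$, $Zf(z+\lambda)$ equals $Zf(z)$ up to a unimodular factor independent of $f$. The map
$Z$ is unitary onto $L^2(Q)$ for every fundamental domain $Q$ of $\Lambda$.
\item[(b)] $Z(\pi(\lambda)f)=\chi_\lambda Zf$, where, up to unimodular constants, the $\chi_\lambda$ run once through
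the characters of $\R^{2d}/\Lambda$.
\item[(c)] $\G(g,\Lambda)$ is a frame with bounds $A,A'$ if and only if $A\le\abs{Zg}^2\le A'$ almost everywhere. It is
then a Riesz basis with the same bounds, and its dual basis is $\G(\tilde g,\Lambda)$, where $Z\tilde g=1/\overline{Zg}$.
\item[(d)] $\abs{Z(\pi(z')f)(z)}=\abs{Zf(z-z')}$ for $z'\in\R^{2d}$, and
$\norm{Zf}_\infty^2\le\sum_{\lambda\in\Lambda}\abs{\ip{f}{\pi(\lambda)f}}$.
\item[(e)] Let $d=1$. If $f\in\Sch$, then $Zf$ is smooth and has a zero. There is $\varphi\in\Sch$ such that the zero set
of $Z\varphi$ is exactly $\Lambda$.
\end{itemize}
\end{prop}

\begin{proof}
Parts (a) and (b) restate \eqref{eq_quasi} and \eqref{eq_diag}, and (c) follows from them. The identity in (d) follows from
the composition law of time-frequency shifts. The inequality holds because, up to unimodular factors, the numbers
$\ip{f}{\pi(\lambda)f}$ are the Fourier coefficients of $\abs{Zf}^2$.

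For (e), define $f_\theta$ by $\widehat{f_\theta}(\xi)=e^{\pi i\theta\xi^2}\hat f(\xi)$. Then
$Z_\theta f(y,\omega)=e^{-\pi i\theta\omega^2}Z_0f_\theta(y-\theta\omega,\omega)$, and $Z_0f_\theta$ is the classical Zak
transform of $\widehat{f_\theta}$. Every continuous classical Zak transform has a zero, and that of $e^{-\pi x^2}$ has
exactly one zero modulo $\Z^2$. By (d), a time-frequency shift moves this zero to the origin.
\end{proof}

\section{Zak transforms of bounded variation}\label{sec_bv}

Throughout this section $d=1$ and $\theta\in(0,1)$ is irrational.

\subsection{The algebra $BV$}
Let $BV\subseteq L^\infty(\T)$ be the Banach algebra of functions of bounded variation, normed by
$\norm{f}_\infty+\operatorname{Var}f$. It is inverse-closed in $L^\infty(\T)$, since
$\operatorname{Var}(1/f)\le\norm{1/f}_\infty^2\operatorname{Var}f$. The operator $U_\theta^{-1}$ is the free Schr\"odinger
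evolution on the circle, and it has the following smoothing property.

\begin{theo}\label{th_osk}
{\rm (Oskolkov \cite{Os}; see also \cite[Section 2.3]{ET}.)} If $\theta$ is irrational and $f\in BV$, then
$\sum_n\hat f(n)e^{-\pi i\theta n^2}e_n$ is the Fourier series of a continuous function.
\end{theo}

By the closed graph theorem, $U_\theta^{-1}:BV\to C(\T)$ is bounded. We also record a well-known refinement for
\emph{badly approximable} $\theta$, that is, when $\abs{n}\abs{m+n\theta}$ is bounded below for integers $m$ and $n\neq0$.

\begin{lemma}\label{lem_holder}
If $\theta$ is badly approximable, then $U_\theta^{-1}$ is bounded from $BV$ to the H\"older space $C^{1/2}(\T)$.
\end{lemma}

\begin{proof}
By a theorem of Hardy and Littlewood \cite{HL}, the sum of $e^{-\pi i\theta n^2}e_n(x)$ over any $N$ consecutive integers
is $O(N^{1/2})$, uniformly in $x$. Let $u_N$ be the part of $U_\theta^{-1}f$ with frequencies $N\le\abs{n}<2N$. Since
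$\hat f(n)=(2\pi in)^{-1}\int e_{-n}\,df$, summation by parts gives $\norm{u_N}_\infty\lesssim N^{-1/2}\norm{f}_{BV}$. By
Bernstein's inequality,
\begin{align*}
\norm{T_tu_N-u_N}_\infty\lesssim\min(N^{-1/2},\abs{t}N^{1/2})\norm{f}_{BV}.
\end{align*}
It remains to sum over $N=1,2,4,\dots$.
\end{proof}

\subsection{Regular windows and their duals}
Let $0<\rho\le\infty$. We call $g\in L^2(\R)$ \emph{regular of width} $\rho$ if there is a holomorphic map
$F:\{\abs{\operatorname{Im}\omega}<\rho\}\to BV$ with $F(\omega)=Z_\theta g(\cdot,\omega)$ for almost every real $\omega$.
By \eqref{eq_quasi} and the identity theorem,
\begin{align}
\label{eq_F}
F(\omega+1)=\Rot F(\omega),\qquad\text{where }\Rot f=e^{\pi i\theta}e_{-1}T_\theta f.
\end{align}
Conversely, every holomorphic $F$ that satisfies \eqref{eq_F} comes from a regular window, because $Z_\theta$ maps onto
$L^2(\T\times[0,1))$. The weighted shift $\Rot$ and its inverse preserve the invertible elements of $BV$, and
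$\norm{\Rot^k}_{BV\to BV}\lesssim1+\abs{k}$ for $k\in\Z$.

\begin{theo}\label{th_regular}
Let $g$ be regular of width $\rho$.
\begin{itemize}
\item[(a)] The function $g$ is continuous, and $\abs{g(x)}\lesssim e^{-2\pi\rho'\abs{x}}$ for every $0<\rho'<\rho$. If
$\theta$ is badly approximable, then $g$ is locally of class $C^{1/2}$.
\item[(b)] If $\G(g,\Lambda_\theta)$ is a frame, then the dual window $\tilde g$ is regular of some positive width.
\item[(c)] If $\eta\in C_c^\infty(\R)$, then $\eta g$ is regular of width $\rho$, and the associated map is
$\omega\mapsto\int\hat\eta(s)F(\omega-s)\,ds$.
\end{itemize}
\end{theo}

\begin{proof}
(a) Put $H(\omega)(x)=e^{2\pi i\omega x}\bigl(U_\theta^{-1}F(\omega)\bigr)(x)$ for $x\in[0,2]$. By Theorem \ref{th_osk},
$H$ is holomorphic with values in $C[0,2]$. For almost every real $\omega$ we have $U_\theta^{-1}F(\omega)=P_\omega g$, and
$P_{\omega+1}g=e_{-1}P_\omega g$. Hence $H$ has period one. Fourier inversion gives
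\begin{align*}
g(x+j)=\int_0^1e^{2\pi i\omega j}H(\omega)(x)\,d\omega,\qquad j\in\Z,
\end{align*}
for almost every $x\in[0,2]$. So $g$ is continuous. Moving the contour to $\operatorname{Im}\omega=\pm\rho'$ yields the
decay. In the badly approximable case, Lemma \ref{lem_holder} allows us to replace $C[0,2]$ by $C^{1/2}[0,2]$.

(b) By Proposition \ref{prop_zak}(c) and the continuity of $F$, we have $\abs{F(\omega)}\ge A^{1/2}$ almost everywhere on
$\T$ for every real $\omega$. Since $BV$ is inverse-closed, $F(\omega)$ is invertible in $BV$. The invertible elements form
an open set, so the same is true in a complex neighborhood of $[0,1]$ and, by \eqref{eq_F}, in a horizontal strip around
$\R$. In a symmetric strip of this kind the map $\omega\mapsto1/\overline{F(\bar\omega)}$ is holomorphic, and on $\R$ it
represents $Z_\theta\tilde g$.

(c) By \eqref{eq_F}, $\norm{F(\omega)}_{BV}\lesssim1+\abs{\omega}$ on each closed substrip of finite width. Thus the
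integral defines a holomorphic map into $BV$. For real $\omega$, its $n$th Fourier coefficient is
$e^{\pi i\theta n^2}(\hat\eta*\hat g)(n+\omega)$, as required by \eqref{eq_zak}.
\end{proof}

\subsection{Construction of bases}
Fix once and for all an even function $\eta\in C_c^\infty(\R)$ with $0\le\eta\le1$, $\eta=1$ on $[-1,1]$, and support in
$[-2,2]$.

\begin{prop}\label{prop_construct}
There is a regular window $g$ of infinite width with $\abs{Z_\theta g}=1$. Moreover, the windows
$g_r(x)=\eta(x/r)g(x)$ satisfy $\norm{Z_\theta g_r-Z_\theta g}_\infty\le C_\eta/r$ for $r>0$, where $C_\eta$ does not
depend on $\theta$.
\end{prop}

\begin{proof}
Let $p(y)=\theta/2-\{y\}$, where $\{y\}$ is the fractional part of $y$. Then $p\in BV$, $\abs{p}\le1$, and
$e^{2\pi ip}=e^{\pi i\theta}e_{-1}$. Let $\chi(\omega)=\frac12+\int_0^\omega e^{-\pi s^2}ds$ and
\begin{align*}
\Phi(\omega)=\sum_{k\ge0}\chi(\omega-k)T_{k\theta}p+\sum_{k<0}\bigl(\chi(\omega-k)-1\bigr)T_{k\theta}p .
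\end{align*}
The coefficients are entire and have Gaussian decay in $k$, locally uniformly in $\omega\in\C$. Hence $\Phi:\C\to BV$ is
entire. Shifting the index gives
\begin{align*}
\Phi(\omega+1)=T_\theta\Phi(\omega)+p .
\end{align*}
Therefore $F=\exp(2\pi i\Phi)$ satisfies \eqref{eq_F} and defines a regular window $g$ of infinite width. For real $\omega$
the function $\Phi(\omega)$ is real, so $\abs{F(\omega)}=1$ and
\begin{align*}
\norm{F'(\omega)}_\infty\le2\pi\sum_{k\in\Z}e^{-\pi(\omega-k)^2}\le4\pi .
\end{align*}
Since $\int\hat\eta=1$, Theorem \ref{th_regular}(c) now gives
\begin{align*}
\norm{Z_\theta g_r-Z_\theta g}_\infty\le4\pi\int r\abs{\hat\eta(rs)}\abs{s}\,ds=C_\eta/r. &\qedhere
\end{align*}
\end{proof}

\section{The amalgam Balian--Low theorem on general lattices}\label{sec_blt}

\subsection{Lattices with a pure modulation}
The proof in \cite{BHW} rests on the continuity of the Zak transform of a window in $\Wc$. Proposition
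\ref{prop_construct} shows that this continuity is lost on general lattices. What remains is continuity in the frequency
variable, together with an averaged form of continuity in time. If the lattice contains a pure modulation, this is enough
for a winding number argument.

\begin{theo}\label{th_obstruction}
Let $\Lambda\subseteq\R^{2d}$ be a symplectic lattice that contains a pure modulation, and let $g\in\Wc$. Then
$\G(g,\Lambda)$ is not a frame.
\end{theo}

We first prove the averaged estimate. Let $G$ be the closure of $B\Z^d$ in $\T^d$. Since $B$ is symmetric, the annihilator
of $G$ is
\begin{align*}
K=\{k\in\Z^d:Bk\in\Z^d\}.
\end{align*}
The pure modulations in $\Lambda_B$ are the points $(0,k)$ with $k\in K\setminus\{0\}$. Let
$Eu(y)=\int_Gu(y+\gamma)\,d\gamma$ be the average over $G$. It retains exactly the Fourier coefficients indexed by $K$. Put
\begin{align*}
\norm{u}_G=\norm{E\abs{u}^2}_\infty^{1/2}.
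\end{align*}

\begin{lemma}\label{lem_fiber}
Let $g\in\Wc$. Then $Z_Bg$ has a representative that is continuous in $\omega$ for almost every $y$, and for every $\rho>0$
\begin{align*}
\Bigl\|\sup_{\abs{\omega}_\infty\le\rho}\abs{Z_Bg(\cdot,\omega)}\Bigr\|_G\le e^{2\pi\rho d}\norm{g}_W .
\end{align*}
\end{lemma}

\begin{proof}
For $k\in K$ and $u\in L^2(\T^d)$ we have $U_B(e_ku)=e^{\pi ik\cdot Bk}e_kU_Bu$. Hence
\begin{align*}
\ip{U_Bu}{e_kU_Bu}=e^{\pi ik\cdot Bk}\ip{u}{e_ku}.
\end{align*}
The map $k\mapsto e^{\pi ik\cdot Bk}$ is a character of $K$, so it equals $e_k(y_0)$ for some $y_0\in\T^d$. Comparing
Fourier coefficients, we get $E\abs{U_Bu}^2=(E\abs{u}^2)(\cdot+y_0)$. In particular,
\begin{align}
\label{eq_UG}
\norm{U_Bu}_G\le\norm{u}_\infty .
\end{align}

For $j\in\Z^d$ and a multi-index $\nu$, let $g_{j,\nu}$ be the function on $\T^d$ that equals $x^\nu g(x+j)$ on $[0,1)^d$.
By Poisson summation, $P_\omega g(x)=\sum_je^{-2\pi i\omega\cdot(x+j)}g(x+j)$. Expanding $e^{-2\pi i\omega\cdot x}$ in a
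power series, we obtain
\begin{align}
\label{eq_series}
Z_Bg(y,\omega)=\sum_{j,\nu}e^{-2\pi i\omega\cdot j}\frac{(-2\pi i\omega)^\nu}{\nu!}\,U_Bg_{j,\nu}(y).
\end{align}
For $\abs{\omega}_\infty\le\rho$ this series is dominated by
$M(y)=\sum_{j,\nu}(2\pi\rho)^{\abs{\nu}}\abs{U_Bg_{j,\nu}(y)}/\nu!$. By \eqref{eq_UG} and Minkowski's inequality,
$\norm{M}_G\le e^{2\pi\rho d}\norm{g}_W$. In particular $M$ is finite almost everywhere. So, for almost every $y$, the
series \eqref{eq_series} converges locally uniformly in $\omega$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_obstruction}]
By Lemma \ref{lem_normal} we may assume that $\Lambda=\Lambda_B$. Fix $k\in K\setminus\{0\}$, and suppose that
$\G(g,\Lambda_B)$ is a frame. Let $w=Z_Bg$ be the representative from Lemma \ref{lem_fiber}. For almost every $y$, the
bounds $A\le\abs{w(y,\omega)}^2\le A'$ and the identities \eqref{eq_quasi} hold for all $\omega$.

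For such $y$, let $2\pi h(y,\omega)$ be the increment of a continuous argument of $t\mapsto w(y,\omega+tk)$ over $[0,1]$.
This defines a measurable real function on $\T^d\times\R^d$, continuous in $\omega$. Since $Bk\in\Z^d$, \eqref{eq_quasi}
gives
\begin{align}
\label{eq_h}
h(y,\omega)\equiv\tfrac12k\cdot Bk-k\cdot y\pmod 1 .
\end{align}
Hence $h(y,\omega)=h(y)$ does not depend on $\omega$. For $l\in\Z^d$, \eqref{eq_quasi} shows that $w(y,l+tk)$ and
$w(y-Bl,tk)$ differ by a factor independent of $t$. Thus $h(y-Bl)=h(y)$, and so $h$ is invariant under $G$ up to null sets.

For $s\in\R^d$ put
\begin{align*}
\Delta_s(y)=\sup_{0\le t\le1}\abs{w(y+s,tk)-w(y,tk)}.
\end{align*}
From \eqref{eq_zak} we have $Z_B(T_{-s}g)(y,\omega)=e^{2\pi is\cdot\omega}w(y+s,\omega)$. Lemma \ref{lem_fiber} therefore
gives
\begin{align*}
\norm{\Delta_s}_G\lesssim\norm{T_{-s}g-g}_W+\abs{s}.
\end{align*}
The right side tends to $0$ with $s$, because $g\in\Wc$.

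If $\Delta_s(y)<A^{1/2}/2$, the quotient $w(y+s,tk)/w(y,tk)$ stays within distance $1/2$ of $1$, and then
$\abs{h(y+s)-h(y)}\le1/6$. The set where the last inequality fails is invariant under $G$, so $E\Delta_s^2\ge A/4$ almost
everywhere on it. For small $s$ this set must be null. Together with \eqref{eq_h}, this shows that for every sufficiently
small $s$
\begin{align*}
h(y+s)-h(y)=-k\cdot s\qquad\text{for almost every }y.
\end{align*}
Take $s=k/N$ with $N$ large and apply this identity $N$ times. We get $h(y+k)-h(y)=-\abs{k}^2$, which is impossible for a
function on $\T^d$.
\end{proof}

\subsection{The characterization in dimension one}

\begin{theo}\label{th_main}
For a lattice $\Lambda\subseteq\R^2$ of covolume one, the following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ contains no pure modulation.
\item[(b)] $\G(g,\Lambda)$ is a frame for some $g\in\Wc$.
\item[(c)] $\G(g,\Lambda)$ is an orthonormal basis for some continuous $g$ that satisfies
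$\abs{g(x)}\lesssim e^{-b\abs{x}}$ for every $b>0$.
\item[(d)] For every nonempty open interval $I$ and every $\eps\in(0,1)$, there is a continuous $g$ with compact support in
$I$ such that $\G(g,\Lambda)$ is a Riesz basis with bounds $1-\eps$ and $1+\eps$, and such that the dual window is
continuous and decays exponentially.
\end{itemize}
\end{theo}

\begin{proof}
Each of (c) and (d) implies (b), and (b) implies (a) by Theorem \ref{th_obstruction}.

Assume (a). Choose $r$ with $C_\eta/r\le\eps/3$. By Lemma \ref{lem_normal}, $\Lambda=S_0\Lambda_\theta$ with
$\theta\in(0,1)$ irrational and with $4ra$ smaller than the length of $I$. Let $g$ and $g_r$ be the windows of Proposition
\ref{prop_construct}, and let $V$ be as in \eqref{eq_V}. By Proposition \ref{prop_zak}(c) and Theorem \ref{th_regular}(a),
the window $Vg$ satisfies (c).

Next, $1-\eps\le\abs{Z_\theta g_r}^2\le1+\eps$, so $\G(g_r,\Lambda_\theta)$ is a Riesz basis with these bounds. By Theorem
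\ref{th_regular}, both $g_r$ and its dual are regular, and hence continuous with exponential decay. The operator $V$
preserves these properties, and $Vg_r$ is supported in $[-2ra,2ra]$. A translate of $Vg_r$ satisfies (d).
\end{proof}

\begin{coro}\label{cor_product}
Let $\Lambda^1,\dots,\Lambda^d\subseteq\R^2$ be lattices of covolume one, and let
\begin{align*}
\Lambda=\{(t,\omega)\in\R^{2d}:(t_j,\omega_j)\in\Lambda^j,\ 1\le j\le d\}.
\end{align*}
Then $\Lambda$ carries a Gabor frame with a window in $\Wc$ if and only if it contains no pure modulation. In that case
the window can be taken continuous and compactly supported.
\end{coro}

\begin{proof}
The lattice is symplectic, so Theorem \ref{th_obstruction} gives one implication. If $\Lambda$ contains no pure
modulation, then no $\Lambda^j$ does, and we take a tensor product of windows from Theorem \ref{th_main}(d).
\end{proof}

\begin{remark}
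For $d\ge2$ we do not decide whether the converse of Theorem \ref{th_obstruction} holds for all symplectic lattices.
\end{remark}

\begin{remark}
Feichtinger and Kaiblinger \cite{FK} proved that, for $g\in M^1$, the lattices on which $g$ generates a frame form an open
set. This fails for continuous compactly supported windows. Indeed, by the density theorem, a window from Theorem
\ref{th_main}(d) generates a frame on no lattice $\tau\Lambda$ with $\tau>1$.
\end{remark}

\section{Sharp decay and regularity}\label{sec_sharp}

In this section $\Lambda\subseteq\R^2$ is a lattice of covolume one, and $Z$ and $\Theta$ are as in Section \ref{sec_zak}.
For $0\le\eps<1$ we say that $\Lambda$ is of \emph{type} $\eps$ if
\begin{align*}
\abs{t\omega}\gtrsim\abs{\lambda}^{-\eps}\qquad\text{for all }\lambda=(t,\omega)\in\Lambda\setminus\{0\}.
\end{align*}
The lattice $8^{-1/4}\{(m+n\sqrt2,m-n\sqrt2):m,n\in\Z\}$ is of type $0$. For almost every $S\in SL_2(\R)$, the lattice
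$S\Z^2$ is of type $\eps$ for every $\eps>0$. Indeed, by the Borel--Cantelli lemma both coordinates of $\lambda$ are then
$\gtrsim\abs{\lambda}^{-1-\eps}$ in absolute value, and the larger one is comparable to $\abs{\lambda}$.

\subsection{Two estimates}
For $\Lambda=\Z^2$ the first estimate is the quantitative Balian--Low theorem of Nitzan and Olsen \cite{NO}. We need it for
arbitrary lattices, and we include a proof based on their idea of smoothing the Zak transform.

\begin{lemma}\label{lem_tail}
If $\G(g,\Lambda)$ is a frame, then for all $R,L\ge1$
\begin{align*}
\int_{\abs{x}\ge R}\abs{g(x)}^2dx+\int_{\abs{\xi}\ge L}\abs{\hat g(\xi)}^2d\xi\gtrsim\frac1{RL}.
\end{align*}
\end{lemma}

\begin{proof}
Put $q(t,\omega)=RL\,\hat\eta(Lt)\hat\eta(R\omega)$ and $f=\int q(z)\pi(z)g\,dz$. Thus $f$ is obtained from $g$ by applying
the Fourier multiplier $\eta(\xi/L)$ and then multiplying by $\eta(x/R)$. So $f\in C_c^\infty(\R)$, and $\norm{g-f}_2^2$ is
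at most twice the left side of the asserted inequality.

For $z'=(t',\omega')$ we have $\pi(z')f-f=\int q'(z)\pi(z)g\,dz$, where
\begin{align*}
q'(t,\omega)=e^{-2\pi i(\omega-\omega')t'}q(t-t',\omega-\omega')-q(t,\omega),\qquad
\norm{q'}_1\lesssim L\abs{t'}+R\abs{\omega'}.
\end{align*}
By Proposition \ref{prop_zak}(c) and (d),
\begin{align*}
\bigl|\abs{Zf(z-z')}-\abs{Zf(z)}\bigr|\le\norm{q'}_1\norm{Zg}_\infty\lesssim L\abs{t'}+R\abs{\omega'}.
\end{align*}
The function $Zf$ has a zero by Proposition \ref{prop_zak}(e). Hence $\abs{Zf}\le A^{1/2}/2$ on a rectangle with sides
$\delta/L$ and $\delta/R$, where $\delta>0$ is independent of $R$ and $L$. We take $\delta$ so small that the rectangle
lies in a fundamental domain. Since $\abs{Zg}\ge A^{1/2}$, we conclude that $\norm{g-f}_2^2\ge A\delta^2/(4RL)$.
\end{proof}

The second estimate is a form of Weyl's inequality for quadratic exponential sums. Write $D_L\psi(x)=L^{1/2}\psi(Lx)$.

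\begin{lemma}\label{lem_theta}
If $\Lambda$ is of type $\eps$, there is a continuous seminorm $\norm{\cdot}_*$ on $\Sch$ such that
\begin{align*}
\abs{\ip{\Theta}{\pi(z)D_L\psi}}\le\max(L,L^{-1})^{\eps/2}\norm{\psi}_*,\qquad \psi\in\Sch,\ z\in\R^2,\ L>0 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\Lambda'=\{(Lt,\omega/L):(t,\omega)\in\Lambda\}$ and $L_+=\max(L,L^{-1})$. The left side is $\abs{Z(D_L\psi)(-z)}$. By
Proposition \ref{prop_zak}(d), its square is at most
\begin{align*}
\sum_{\lambda'\in\Lambda'}\abs{\ip{\psi}{\pi(\lambda')\psi}}\le
\norm{\psi}_{**}^2\sum_{\lambda'\in\Lambda'}(1+\abs{\lambda'})^{-3},
\end{align*}
for a suitable continuous seminorm $\norm{\cdot}_{**}$. If $\lambda'=(Lt,\omega/L)$ satisfies $0<\abs{\lambda'}\le1$, then
$\abs{(t,\omega)}\le L_+$, and hence $\abs{\lambda'}^2\ge2\abs{t\omega}\gtrsim L_+^{-\eps}$. So every unit square contains
$O(L_+^{\eps})$ points of $\Lambda'$, and the last sum is $O(L_+^\eps)$.
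\end{proof}

\subsection{Optimal windows}
Zak transforms with a single anisotropic singularity were used in \cite{BCGP} to obtain orthonormal bases on $\Z^2$ with
nearly optimal $L^2$ moments. We use a singularity of this kind as well. On lattices of small type, Lemma \ref{lem_theta}
turns it into pointwise bounds, which cannot hold on $\Z^2$.

\begin{theo}\label{th_pointwise}
Let $\alpha,\beta>1$.
\begin{itemize}
\item[(a)] If $\G(g,\Lambda)$ is a frame and $g$ satisfies \eqref{eq_decay}, then $(\alpha-1)(\beta-1)\le1/4$.
\item[(b)] If $\Lambda$ is of type $\eps$ and $(\alpha-1)(\beta-1)\le(1-\eps)^2/4$, then there is a window $g$ satisfying
\eqref{eq_decay} such that $\G(g,\Lambda)$ is an orthonormal basis.
\end{itemize}
In particular, all pairs allowed by (a) occur on lattices of type $0$, and all pairs with $(\alpha-1)(\beta-1)<1/4$ occur
on almost every lattice.
\end{theo}

\begin{proof}
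(a) Lemma \ref{lem_tail} gives $R^{1-2\alpha}+L^{1-2\beta}\gtrsim(RL)^{-1}$. Take $L=R^{(2\alpha-1)/(2\beta-1)}$ and let
$R\to\infty$. We obtain $(2\alpha-2)(2\beta-1)\le2\alpha-1$, which is the assertion.

(b) Put $\kappa=2(\alpha-1)/(1-\eps)$, so that
\begin{align}
\label{eq_kappa}
\alpha=1+\frac{\kappa(1-\eps)}2,\qquad \beta\le1+\frac{1-\eps}{2\kappa}.
\end{align}
For $r>0$ let $\delta_r(t,\omega)=(r^\kappa t,r\omega)$.

We first define the window. Let $\varphi$ be as in Proposition \ref{prop_zak}(e). Let $Q$ be a fundamental parallelogram
centered at $0$, and let $D$ be a closed disc centered at $0$ in the interior of $Q$. Each curve $r\mapsto\delta_rz$,
$z\neq0$, crosses $\partial D$ once and transversally. So there is a smooth unimodular function $v$ on
$\R^2\setminus\{0\}$ such that
\begin{align*}
v\circ\delta_r=v\quad(r>0),\qquad v=Z\varphi/\abs{Z\varphi}\quad\text{on }\partial D.
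\end{align*}
The functions $v$ and $Z\varphi/\abs{Z\varphi}$ have the same winding number about $0$. Hence
$v=e^{iu}Z\varphi/\abs{Z\varphi}$ on $D\setminus\{0\}$, with $u$ smooth and real. Choose a smooth real function $\zeta_1$,
supported in the interior of $D$ and equal to $1$ on a smaller concentric disc $D'$. Let $m$ be the $\Lambda$-periodic
function that equals $e^{i\zeta_1u}/\abs{Z\varphi}$ on $Q$. It is smooth outside $\Lambda$. Define $g$ by $Zg=mZ\varphi$.
Then $\abs{Zg}=1$, so $\G(g,\Lambda)$ is an orthonormal basis. Also $Zg=v$ on $D'$.

Next we decompose $g$. Choose a smooth function $\zeta$, supported in $D'$ and equal to $1$ near $0$, and put
$\sigma=v\,(\zeta-\zeta\circ\delta_2)\in C_c^\infty(\R^2)$. In $L^2(Q)$ we have
\begin{align*}
Zg=(1-\zeta)mZ\varphi+\sum_{k\ge0}\sigma\circ\delta_{2^k},
\end{align*}
and every term of the sum is supported in $D'$. Let $g=g_*+\sum_kg_k$ be the corresponding decomposition. The periodic
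extension of $(1-\zeta)m$ is smooth. By Proposition \ref{prop_zak}(b), $g_*$ is therefore a combination of the functions
$\pi(\lambda)\varphi$ with rapidly decreasing coefficients, and so $g_*\in\Sch$.

Fix $k$, and write $R=2^k$ and $L=R^\kappa$. For $f\in\Sch$ we have
$\ip{g_k}{f}=\int\sigma(\delta_Rz)\overline{Zf(z)}\,dz$. In the sense of distributions, this means that
\begin{align*}
g_k=\iint\sigma(Lt,R\omega)\,M_\omega T_t\Theta\,dt\,d\omega,\qquad
\widehat{g_k}=\iint\sigma(Lt,R\omega)\,T_\omega M_{-t}\widehat\Theta\,dt\,d\omega .
\end{align*}
Integrating the first formula in $\omega$ and the second in $t$, we find
\begin{align}
\label{eq_gk}
g_k(x)=\frac1R\bigl(\Theta*\psi_{x/R}(L\,\cdot)\bigr)(x),\qquad
\widehat{g_k}(\xi)=\frac1L\bigl(\widehat\Theta*\tilde\psi_{\xi/L}(R\,\cdot)\bigr)(\xi),
\end{align}
where
\begin{align*}
\psi_s(t)=\int\sigma(t,\omega)e^{2\pi is\omega}d\omega,\qquad
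\tilde\psi_s(\omega)=\int\sigma(t,\omega)e^{2\pi it\omega/(RL)}e^{-2\pi ist}dt .
\end{align*}
Every Schwartz seminorm of $\psi_s$ and of $\tilde\psi_s$ is $O((1+\abs{s})^{-N})$ for every $N$, uniformly in $k$.

Write $\psi^*(t)=\overline{\psi(-t)}$. The first convolution in \eqref{eq_gk} equals
$L^{-1/2}\ip{\Theta}{T_xD_L\psi_{x/R}^*}$. The second equals $R^{-1/2}\ip{\Theta}{M_\xi D_{1/R}\phi}$, where
$\hat\phi=\tilde\psi_{\xi/L}^*$. Lemma \ref{lem_theta} and \eqref{eq_kappa} now give
\begin{align*}
\abs{g_k(x)}&\lesssim R^{-1}L^{-(1-\eps)/2}(1+\abs{x}/R)^{-N}=R^{-\alpha}(1+\abs{x}/R)^{-N},\\
\abs{\widehat{g_k}(\xi)}&\lesssim L^{-1}R^{-(1-\eps)/2}(1+\abs{\xi}/L)^{-N}\le L^{-\beta}(1+\abs{\xi}/L)^{-N}.
\end{align*}
Both $R$ and $L$ run through geometric progressions. Taking $N>\max(\alpha,\beta)$ and summing over $k$, we obtain
\eqref{eq_decay}.
\end{proof}

On almost every lattice, the two conclusions of the amalgam Balian--Low theorem thus fail for one and the same window.

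\begin{coro}
For almost every lattice $\Lambda\subseteq\R^2$ of covolume one and every integer $n\ge0$, there is an orthonormal basis
$\G(g,\Lambda)$ with $g\in C^n(\R)$ and $g,\hat g\in\Wc$.
\end{coro}

\begin{proof}
Apply Theorem \ref{th_pointwise}(b) with $\beta=n+2$ and with $\alpha>1$ close to $1$.
\end{proof}

Finally, we determine how regular the windows in Theorem \ref{th_main}(d) can be.

\begin{coro}
If $g\in C^s(\R)$ is compactly supported and $s>1/2$, then $g$ generates a frame on no lattice of covolume one. If
$\Lambda$ is of type $0$, the window in Theorem \ref{th_main}(d) can be taken in $C^{1/2}(\R)$.
\end{coro}

\begin{proof}
We may assume that $s<1$. Then $\norm{T_tg-g}_2\lesssim\abs{t}^s$. Averaging the square of this bound over
$0\le t\le1/L$ gives $\int_{\abs{\xi}\ge L}\abs{\hat g}^2\lesssim L^{-2s}$. If $\G(g,\Lambda)$ were a frame, this would
contradict Lemma \ref{lem_tail} for a fixed large $R$ as $L\to\infty$.

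Now let $\Lambda=S_0\Lambda_\theta$ be of type $0$. It contains no pure modulation. If $n\ne0$ and $\abs{m+n\theta}\le1$,
the point $S_0(m+n\theta,n)$ has first coordinate $a(m+n\theta)$ and second coordinate $O(\abs{n})$. Hence $\theta$ is
badly approximable. By Theorem \ref{th_regular}(a), the compactly supported window constructed in the proof of Theorem
\ref{th_main} belongs to $C^{1/2}(\R)$.
\end{proof}

\end{document}
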